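\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title{Alexandrov spaces are triangulable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite-dimensional Alexandrov space has a triangulation in which all extremal subsets are subcomplexes.
We also show that the links and iterated links of the extremal stratification are CS sets.
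If there are no proper extremal subsets, then the space carries a PL manifold structure and, as conjectured by Fujioka, its iterated spaces of directions are topological spheres.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Throughout, an \textit{Alexandrov space} is a complete finite-dimensional geodesic space with curvature bounded below \cite{BGP}.
It may be noncompact and may have boundary.
Our main result is the following.

\begin{thm}\label{thm:main}
Every Alexandrov space is homeomorphic to a locally finite simplicial complex in such a way that each extremal subset corresponds to a subcomplex.
\end{thm}

Let us recall what was known.
Perelman \cite{Per:alex}, \cite{Per:mor} showed that Alexandrov spaces are MCS spaces: they are locally cones over spaces of the same kind.
Perelman--Petrunin \cite{PP} stratified them by the main parts of primitive extremal subsets.
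Using Kapovitch's relative fibration theorem \cite[\S9]{K:stab}, Fujioka \cite[Theorem 1.1]{F} proved that this extremal stratification is a \textit{CS stratification} in the sense of Siebenmann \cite{Si}.
This means that the strata are manifolds and that, along a $k$-dimensional stratum, the space is locally isomorphic to $\R^k\times C(L)$ for a compact stratified \textit{link} $L$.
Recently Alattar--Tadman \cite{AT} proved that the MCS stratification of any MCS space is CS.

All these statements are local, and they hold for topological manifolds, which need not be triangulable \cite{Ma}.
Triangulability of Alexandrov spaces is listed as open in \cite[Remark 1.6]{F}, even in the absence of proper extremal subsets.
As noted in \cite{BN}, it was not known whether they are homeomorphic to CW complexes.

We also sharpen the local statement.
The links in \cite{F} and \cite{AT}, with their induced stratifications, are not shown to be CS.
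The next theorem answers \cite[Question 3.4]{F}.

\begin{thm}\label{thm:link}
For each primitive extremal subset $E$ there is a compact CS set $L_E$ that is a link of the extremal stratification along the main part of $E$.
The strata of $L_E$ are indexed by the primitive extremal subsets $F\supsetneq E$, and $L_F$ is a link of $L_E$ along the stratum indexed by $F$.
Thus all iterated links can be taken to be CS sets.
\end{thm}

\subsection{Further results}

The following was conjectured in \cite[Conjecture 1.3]{F}.
It was proved there for the first space of directions and for polyhedral spaces.
Kapovitch \cite{K:reg} had obtained the same conclusion for noncollapsed limits of Riemannian manifolds.

\begin{thm}\label{thm:iter}
If a point of an Alexandrov space lies in no proper extremal subset, then all iterated spaces of directions at this point are homeomorphic to spheres.
\end{thm}

That conjecture was motivated by the expectation of a PL structure, which we also confirm.

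\begin{thm}\label{thm:pl}
An Alexandrov space without proper extremal subsets is homeomorphic to a PL manifold.
\end{thm}

It is not enough to assume that the space is a topological manifold: Ge--Qian \cite{GQ} give Alexandrov topological manifolds with no PL structure in every dimension $\ge5$.
In dimension four, Theorem \ref{thm:main} settles which manifolds carry Alexandrov metrics, a question raised in \cite[\S1]{K:reg}.

\begin{cor}\label{cor:four}
A closed topological $4$-manifold admits an Alexandrov metric if and only if it is smoothable.
\end{cor}

The proof of Theorem \ref{thm:main} has two ingredients.
The first is that Perelman's Morse theory applies to the \textit{differences} $u_j-u_0$ of semiconcave functions with pairwise obtuse gradients.
Every almost linear DC submersion has this form, so we can use hypersurfaces that meet at arbitrary angles.
The second is a procedure that cuts the space along such hypersurfaces, from the most singular points to the least singular ones, into cells that are cones over their boundaries.
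Coning then produces the triangulation, and no PL structures have to be glued.

Several ideas are borrowed.
The induction in Theorem \ref{thm:cn} is Perelman's \cite{Per:mor}, and our tight tuples are a variant of Petrunin's tight maps \cite[\S8]{Pet}.
Control functions are standard for DC maps \cite{VZ}, and decompositions into cones appear in \cite{Mc}.
Quantitative general position goes back to Whitney \cite{Wh}, and the Lov\'asz local lemma was used for it in \cite{BDG}.
The last two steps of the proof of Theorem \ref{thm:fiber} follow the pattern of \cite[2.3]{Per:col} and \cite[\S3]{F}.

\step{Organization}
Section \ref{sec:pre} collects the results we quote.
Section \ref{sec:reg} develops the Morse theory of difference maps, and Section \ref{sec:tube} constructs the local pieces of the decomposition.
Theorem \ref{thm:main} is proved in Section \ref{sec:main}.
Section \ref{sec:link}, which is independent of Sections \ref{sec:tube} and \ref{sec:main}, proves Theorems \ref{thm:link} and \ref{thm:iter}.
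Section \ref{sec:pl} proves Theorem \ref{thm:pl} and Corollary \ref{cor:four}.

\section{Preliminaries}\label{sec:pre}

We fix the dimension $n\ge1$ of our Alexandrov spaces.
Constants implied by $O(\cdot)$ depend only on $n$.
We write $|xy|$ for distance, $d_A$ for the distance function from $A$, and $\Sigma_x$ and $T_x$ for the space of directions and the tangent cone.

\subsection{Marked spaces}

A \textit{marked space} is a locally compact metrizable space with a locally finite indexed family of closed subsets, its \textit{marks}.
Marks are inherited by subspaces and by products with unmarked spaces.
Homeomorphisms are required to preserve every mark.
An Alexandrov space is always marked by its extremal subsets.

We write $C(L)$ and $\bar C(L)$ for the open and closed cones over $L$, with vertex $o$.
The cone over the empty set is a point.
When a marked space is identified with a cone, it is understood that each mark is either empty or a subcone, possibly $\{o\}$.
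A marked space is \textit{MCS} if every point has a neighborhood pointed homeomorphic to $C(L)$, where $L$ is a compact MCS space of one dimension less; the induction starts with the empty set.
This class is closed under suspensions and under products with Euclidean spaces and orthants, also if the coordinate half-spaces are added as marks.

A continuous map $\pi:M\to B$ from a marked space to a metrizable space is a \textit{submersion} if every point of $M$ has an open neighborhood homeomorphic over $B$ to $F\times B'$, with $F$ MCS and $B'$ open in $B$.

\begin{thm}[{Siebenmann \cite[5.4, 5.10, 6.14, 6.16]{Si}}]\label{thm:si}
A proper submersion is a locally trivial bundle of marked spaces.
\end{thm}

See \cite[\S9]{K:stab} and \cite[\S2]{F} for its use with extremal subsets as marks.
If $B$ is a product of intervals, a bundle over $B$ is trivial, and a bundle over $B\times J$ is pulled back from $J$.

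\subsection{Semiconcave functions}

We follow \cite{Pet}.
A locally Lipschitz function $\phi$ is \textit{$\lambda$-concave} if $\phi''\le\lambda$ along unit speed geodesics; if there is boundary, this is required on the double.
It is \textit{strictly concave} if $\lambda<0$, and \textit{semiconcave} if it is locally $\lambda$-concave for some $\lambda$.
Sums and minima of semiconcave functions are semiconcave, and so is $d_A$ outside $A$.
Lipschitz constants are meant locally.
The differential $d\phi$ is concave and positively homogeneous on $T_x$.
The point $x$ is \textit{critical} if $d\phi\le0$, and a vector $s\in T_x$ \textit{supports} $\phi$ if $d\phi\le-\langle s,\cdot\rangle$.
We use the following facts.

\begin{enumerate}
\item[(S1)] If $\xi$ minimizes $d\phi$ on $\Sigma_x$, then $-d\phi(\xi)\,\xi$ supports $\phi$ \cite[\S1.3]{Pet}.
Also $d(d_q)=\min_\eta(-\langle\eta,\cdot\rangle)$, where $\eta$ runs over the directions of shortest paths to $q$.
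\item[(S2)] Let $s\oplus s'$ be twice a midpoint of $s,s'\in T_x$.
Then $|s\oplus s'|\le|s|+|s'|$, and $\psi(s\oplus s')\ge\psi(s)+\psi(s')$ for every concave homogeneous $\psi$.
Taking $\psi=-\langle\cdot,w\rangle$ shows that if $s,s'$ support $\phi,\phi'$, then $s\oplus s'$ supports $\phi+\phi'$.
\item[(S3)] In every direction there starts a quasigeodesic, a unit speed curve along which all $\lambda$-concave functions are $\lambda$-concave \cite[\S5, Appendix A]{Pet}.
Hence, if $\phi$ is $\lambda$-concave on $B(x,2s)$, then on $\Sigma_x$
\[d\phi\ge s^{-1}\min_{\bar B(x,s)}(\phi-\phi(x))-\lambda s/2.\]
A bound $d\phi\ge-b$ for all directions in an open set makes $\phi$ $b$-Lipschitz there.
\item[(S4)] For every point $p$ and $\Lambda>0$ there is a $1$-Lipschitz $(-\Lambda)$-concave function near $p$.
It can be chosen so that, along a noncollapsing sequence converging to the given space, it is a limit of such functions on balls of fixed radius (\cite[3.6]{Per:mor}, \cite[4.2]{K:reg}, \cite[\S7]{Pet}).
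\end{enumerate}

\subsection{Extremal subsets}

A closed subset $E$ is \textit{extremal} if, for each $q\notin E$, every local minimum point of $d_q|_E$ is critical for $d_q$.
Extremal subsets form a locally finite family, closed under unions and intersections, and their tangent cones exist and are extremal \cite{PP}.
Since gradient flows preserve them \cite[\S4.1]{Pet}, we have:
\begin{enumerate}
\item[(S5)] If $\phi$ is semiconcave and $E$ is extremal, then every local maximum point of $\phi|_E$ is critical for $\phi$.
\end{enumerate}
An extremal subset $E$ is \textit{primitive} if it is not a union of two smaller ones.
Its \textit{main part} $\mathring E$ is obtained by deleting all smaller extremal subsets.
The main parts partition the space and form the extremal stratification.

\subsection{Families}

By a \textit{family} $(X_t)_{t\in J}$ we mean either a constant family over $J=[0,1]$, or a noncollapsing pointed Gromov--Hausdorff convergent sequence together with its limit, indexed by $J=\{1,1/2,\dots,0\}$.
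In the second case the marks are finitely many convergent sequences of extremal subsets together with their limits, which are extremal \cite[\S4.1]{Pet}.
The union of the $X_t$ has a natural topology.
Functions on a family are continuous, and all their constants are locally uniform in $t$.
A single space is regarded as a constant family.

\section{Regular maps}\label{sec:reg}

\begin{dfn}
A tuple $u=(u_0,\dots,u_k)$ of semiconcave functions on an open set is \textit{tight} if there is $c>0$ such that at every point there are vectors $s_0,\dots,s_k$ with
\[s_j\text{ supporting }u_j,\qquad|s_j|\le1/c,\qquad du_i(s_j)\ge c\quad(i\ne j).\]
It is \textit{ascending} at $x$ if $du_j(\xi)>0$ for some $\xi\in\Sigma_x$ and all $j$.
Its \textit{difference map} is $\bar u=(u_1-u_0,\dots,u_k-u_0)$.

A map $f$ to $\R^k$ is \textit{regular of rank $k$} at $x$ if near $x$ it is an invertible affine transform of such a difference map.
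It is \textit{extendable} at $x$ if $(f,w)$ is regular at $x$ for some function $w$.
The constant map to $\R^0$ is regular.
\end{dfn}

\begin{lem}\label{lem:tight}
Let $u=(u_0,\dots,u_k)$ be tight.
\begin{enumerate}
\item We have $k\le n$.
\item Tightness persists if the $u_j$ are multiplied by positive constants, or if semiconcave functions with sufficiently small Lipschitz constants are added to them.
\item If $u$ is ascending at $x$, then $(\bar u,u_0)$ is regular near $x$, also in a family.
\item The differential $d_xu$ is tight on $T_x$, with the same constant $c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\langle s_i,s_j\rangle\le-du_i(s_j)<0$.
Apply this at a point whose tangent cone is $\R^n$.

(2) Replace $s_j$ by $s_j\oplus s_j'$, where $s_j'$ is the short vector given by (S1) for the function added to $u_j$.
The claim about constants is clear.

(3) Choose $q$ close to $x$ in an ascending direction.
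By semiconcavity there is $b>0$ such that $du_j(\eta)\ge b$ for all $j$ and every direction $\eta$ of a shortest path to $q$ from a point near $x$.
In a family this holds with lifts of $q$.
Such an $\eta$ supports $d_q$, and
\[d(d_q)(s_j)=\min_\eta(-\langle\eta,s_j\rangle)\ge\min_\eta du_j(\eta)\ge b.\]
So $(d_q,u_0,\dots,u_k)$ is tight near $x$.
By (2), so is $(\beta d_q,u_0+\beta d_q,\dots,u_k+\beta d_q)$ for small $\beta>0$.
Its difference map is $u$, a linear transform of $(\bar u,u_0)$.

(4) The rescaled tuples $u^i$ on $iX$ converge to $u^\infty=d_xu$ and are tight with constant $c$.
Fix $z\in T_x$, lifts $z_i\to z$, an index $j$, a number $\tau>0$, and finitely many directions $\eta_a$ of shortest paths from $z$.
Choose $q_a$ on these paths close to $z$, and lift them.
As in (3), at all points of $iX$ near $z_i$ the vector $s_j$ increases $d_{q_a}$ at rate at least $m_a=d_zu_j^\infty(\eta_a)-\tau$, and increases $u^i_l$ ($l\ne j$) at rate at least $c$.
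Hence, for small $r$ independent of $i$, there is a point within $(1/c+\tau)r$ of $z_i$ at which these functions have increased by at least $(m_a-\tau)r$ and $(c-\tau)r$.
Indeed, the set of $r$ with this property is closed, and any element can be increased by moving in the direction $s_j$.
Letting $i\to\infty$ and then $r\to0$, we get $s\in T_z$ with
\[|s|\le1/c+\tau,\qquad d_zu_l^\infty(s)\ge c-\tau,\qquad-\langle\eta_a,s\rangle\ge d_zu^\infty_j(\eta_a)-2\tau.\]
Now let $\tau\to0$ and let the $\eta_a$ exhaust a dense subset of $\Sigma_z$.
\end{proof}

\begin{lem}\label{lem:peak}
Let $u$ be tight and strictly concave on $B(p,3r)$, and let $\sigma\in\bar B(p,r)$ be a critical point of $m=\min_ju_j$.
Then $\sigma$ is the unique maximum point of $m$ in $\bar B(p,r)$, we have $\bar u(\sigma)=0$, and $u$ is ascending at every other point of $\bar u^{-1}(0)\cap\bar B(p,r)$.
\end{lem}

\begin{proof}
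The first claim follows from strict concavity of $m$.
If $u_j(\sigma)>m(\sigma)$ for some $j$, then $dm(s_j)>0$ at $\sigma$, which is impossible.
If $z\ne\sigma$ and $\bar u(z)=0$, then $u_j(\sigma)>u_j(z)$ for all $j$, so a direction from $z$ to $\sigma$ is ascending.
\end{proof}

\begin{thm}\label{thm:cn}
Let $f$ be regular of rank $k$ at a point $p\in X_{t_0}$ of a family.
Then $p$ has arbitrarily small neighborhoods $V$ with homeomorphisms
\[V\to D\times J'\times C(L)\]
whose first two components are $(f,t)$ and which send $p$ to $(f(p),t_0,o)$.
Here $D$ is an open convex subset of $\R^k$, $J'$ is a neighborhood of $t_0$, and $L$ is a compact MCS space.
In particular, $(f,t)$ is a submersion near $p$.

If $f$ is not extendable at $p$, we may also arrange the following.
Outside the \emph{ridge} $D\times J'\times\{o\}$ there is a regular map $(f,w)$, and for each $t$ it differs by a homeomorphism of the target from $(f,g)$, where $g$ is the radial coordinate of the cone.
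\end{thm}

\begin{proof}
We use reverse induction on $k$; there is nothing to prove for $k>n$.
We may assume that $f=\bar u$ and $u(p)=0$.
Adding one function to all the $u_j$ does not change $f$.
So by (S4) and Lemma \ref{lem:tight}(2), we may assume that the $u_j$ are strictly concave.

If $u$ is ascending at $p$, then $f$ is extendable.
Apply the induction hypothesis to $(f,u_0)$ and absorb the last coordinate into the cone.

Otherwise $p$ is critical for $\min u_j$.
Let $B_t\subset X_t$ be closed balls of a small fixed radius about lifts of $p$.
For $v\in\R^k$ put
\[m_v=\min\{u_0,u_1-v_1,\dots,u_k-v_k\}.\]
By Lemma \ref{lem:peak}, $m_0<0$ on $B_{t_0}\setminus\{p\}$.
Hence, for $(v,t)$ near $(0,t_0)$, the maximum of $m_v$ on $B_t$ is attained near $p$.
By the same lemma the maximum point $\sigma(v,t)$ is unique, hence continuous in $(v,t)$.
It lies in $f^{-1}(v)$, and $u$ is ascending at the other points of $f^{-1}(v)\cap B_t$.
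If a mark contains $p$, then the maximum of $m_v$ on its intersection with $B_t$ is also attained near $p$, and by (S5) it is attained at $\sigma(v,t)$.
The remaining marks miss a neighborhood of $p$.

Put $g(z)=u_0(\sigma(f(z),t))-u_0(z)$ for $z\in B_t$.
This function is nonnegative and vanishes exactly on the image of $\sigma$.
For small $D$, $J'$ and $a>0$, the set $V=\{f\in D,\ t\in J',\ g<a\}$ stays away from the boundaries of the $B_t$.
The map
\[(f,t,g):V\setminus g^{-1}(0)\to D\times J'\times(0,a)\]
is therefore proper.
It differs from $(f,t,u_0)$ by a homeomorphism of the target, so it is a submersion by Lemma \ref{lem:tight}(3) and induction.
By Theorem \ref{thm:si} it is a trivial bundle after shrinking $J'$, with a compact, possibly empty, MCS fiber $L$.
Adding the image of $\sigma$ as the ridge gives the required homeomorphism.
\end{proof}

A \textit{control} for a map $f$ to $\R^k$ is a function $P$ such that $P+\langle a,f\rangle$ is $\lambda$-concave for some $\lambda$ and all $|a|\le1$.
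Controls add when maps are added.

\begin{lem}[Isotopy]\label{lem:iso}
Let $w_j^t=(1-t)w_j^0+tw_j^1$, $0\le t\le1$, be finitely many continuous functions on an open set $U\subset X$.
Let $K_t\subset U$ be defined by a fixed list of conditions of the form $w_j^t\ge0$ or $w_j^t=0$, and assume that all $K_t$ lie in one compact subset of $U$.
Suppose that, for each $x\in K_t$, the functions $w_j^t$ vanishing at $x$ form a regular map at $x$, and the corresponding $w_j^1-w_j^0$ have controls near $x$.
Then there is a homeomorphism $K_0\to K_1$ that preserves the extremal subsets and the sign of each $w_j^t$.
\end{lem}

\begin{proof}
Fix $x\in K_{t_0}$.
After an affine change, the functions vanishing at $(x,t_0)$ form the map $\bar u+(t-t_0)e$, where $u$ is tight and $e$ has a control $P$.
This is the difference map of the tuple
\[u_j+|t-t_0|P+(t-t_0)e_j\qquad(e_0=0),\]
which is tight for $t$ near $t_0$.
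By Theorem \ref{thm:cn}, the projection $\bigcup_tK_t\times\{t\}\to[0,1]$ is a submersion, with the sets $\{\pm w_j^t\ge0\}$ as additional marks.
It is proper, so Theorem \ref{thm:si} applies.
\end{proof}

\section{Charts and tubes}\label{sec:tube}

\subsection{Charts}

\begin{dfn}
Let $f$ be a map to $\R^k$ with a $\delta$-Lipschitz control.
We call $f$ \textit{$\delta$-small} if it is $\delta$-Lipschitz.
We call it a \textit{$\delta$-chart of rank $k$} if at every point
\[\Bigl|\max_{\xi\in\Sigma_x}\langle a,df(\xi)\rangle-1\Bigr|\le\delta\qquad\text{for all unit vectors }a\in\R^k.\]
A $\delta$-chart \textit{at $x$} is one defined on a neighborhood of $x$.
\end{dfn}

The sum of a $\delta$-chart and a $\delta'$-small map is a $(\delta+\delta')$-chart.
The composition of a $\delta$-chart with a \textit{coisometry}, a linear map with orthonormal rows, is a $\delta$-chart.
Let $a_0,\dots,a_k\in\R^k$ be unit vectors with $\langle a_i,a_j\rangle=-1/k$ for $i\ne j$; if $k=0$, put $a_0=0$.

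\begin{lem}\label{lem:chart}
There is $\bar\delta=\bar\delta(n)>0$ with the following property.
If $f$ is a $\bar\delta$-chart of rank $k\le n+1$ and $P$ is any $\bar\delta$-Lipschitz control for $f$, then $u_j=P+\langle a_j,f\rangle$ is a tight tuple.
In particular, $f$ is regular and $k\le n$.
\end{lem}

\begin{proof}
Let $k\ge1$, and let $\xi$ minimize $du_j$ on $\Sigma_x$.
Then $\langle a_j,df(\xi)\rangle\le-1+3\bar\delta$ and $|df(\xi)|\le1+\bar\delta$, so $|df(\xi)+a_j|\le3\sqrt{\bar\delta}$.
Thus $du_i(\xi)\ge1/k-3\sqrt{\bar\delta}-\bar\delta$ for $i\ne j$.
Now use (S1), and note that $\bar u$ is an invertible linear transform of $f$.
\end{proof}

Suppose that $P$ is $\delta$-Lipschitz and $P\pm w$ are $\lambda$-concave on $B(x,2s)$, with $\lambda\ge0$.
Then (S3) and concavity along shortest paths give
\begin{align}
\max_{\Sigma_x}|dw|&\le s^{-1}\max_{\bar B(x,s)}|w-w(x)|+2\delta+\lambda s,\label{eq:up}\\
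\max_{\Sigma_x}dw&\ge s^{-1}(w(z)-w(x))-2\delta-\lambda s\label{eq:low}
\end{align}
for every $z\in\bar B(x,s)$ with $w(z)>w(x)$.

Fix $\nu>0$.
We call $f$ a \textit{unit $\delta$-chart about $x$} if the space has curvature $\ge-\delta$, we have $\vol B(x,1)\ge\nu$, and $f$ is a $\delta$-chart on $B(x,1/\delta)$ whose control has concavity constant $\lambda=\delta$.
Constants in this section may depend on $n$ and $\nu$.

\begin{lem}\label{lem:limit}
\begin{enumerate}
\item Let $f_i$ be unit $\delta_i$-charts of rank $k$ about $x_i\in X_i$, with $f_i(x_i)=0$ and $\delta_i\to0$.
Then a subsequence converges without collapse to the projection $\R^k\times Y\to\R^k$, where $Y$ is nonnegatively curved.
\item Given $\ep,\varkappa,R>0$, there is $\delta>0$ with the following property.
Let $f,f'$ be unit $\delta$-charts about $x$, where $f$ has rank $k$, and suppose there is no $\ep$-chart of rank $k+1$ at $x$.
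Then there is an affine map $A$ with coisometric linear part such that $f'-A\circ f$ is $\varkappa$-small and bounded by $\varkappa$ on $B(x,R)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a unit vector $a$, the limit $\langle a,f\rangle$ is $1$-Lipschitz.
The gradient curves of $P_i\pm\langle a,f_i\rangle$, where $P_i$ is the control, converge to the two halves of a line along which $\langle a,f\rangle$ has slope $1$.
By the splitting theorem, $\langle a,f\rangle$ is the coordinate of an $\R$-factor.
As this holds for all $a$, the claim follows.

(2) Take a sequence of counterexamples with $\delta\to0$, normalized to vanish at $x$.
By (1), the limits of $f$ and $f'$ are coisometries on the maximal Euclidean factor.
Suppose their components span a space of dimension greater than $k$.
Then a fixed linear transform of $(f,f')$ converges to a coisometry onto $\R^{k+1}$.
By \eqref{eq:up} and \eqref{eq:low} it is eventually an $\ep$-chart at $x$, a contradiction.
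Hence $f'-A\circ f\to0$ for a coisometry $A$, and \eqref{eq:up} shows that this difference is eventually $\varkappa$-small.
\end{proof}

\subsection{Tubes}

For a chart $f$ put
\[d_f^\perp(z,z')=\sqrt{\max\{0,|zz'|^2-|f(z)-f(z')|^2\}}.\]
In the limit $\R^k\times Y$ this is the distance between the $Y$-coordinates.

\begin{lem}\label{lem:tube}
Given $\ep\in(0,\bar\delta]$, $R\ge10$ and $\eta\in(0,1)$, there are $\eta',\delta>0$ with the following property.
For every unit $\delta$-chart $f$ of rank $k$ about $x$ with $f(x)=0$, there are $r\in[\eta',\eta]$ and finitely many continuous functions $g$ on $B(x,R)$ such that:
\begin{enumerate}
\item the sets $\{g\le r\}$ are disjoint, and the sets $\{g<r\}$ cover all points of $\bar B(x,1)$ at which there is no $\ep$-chart of rank $k+1$;
\item $(f,g)$ is an $\ep/2$-chart on $\{r/2<g<2r\}$;
\item $|g(z)-g(z')|\le d_f^\perp(z,z')+r/10$ for all $z,z'$, and $d^\perp_f(z,z')\le3r$ if $g(z),g(z')\le r$;
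\item $\{f=0,\ g\le r\}$ is a closed cone over $\{f=0,\ g=r\}$, as a marked space.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose the claim fails along a sequence with $\eta',\delta\to0$.
Pass to the limit $\R^k\times Y$ of Lemma \ref{lem:limit}(1), whose points we write as $(v,z)$.
We omit the index of the sequence, and statements about its members are meant for all large indices.
Let $P_f$ be the control of $f$, normalized so that it tends to zero.

Fix $y\in Y$ within distance $1$ of the base point.
Let $g$ be the distance function from compact sets converging to $\bar B(0,2R)\times\{y\}$, so that $g\to d_y$ on $B(x,R+1)$.
We first show that (2)--(4) hold for each fixed $r\le r_y$, where $r_y>0$ depends on $y$.
Property (3) is clear from the limit.

\step{Step 1}
We prove (2).
Let $\tau>0$ be small in terms of $n$ and $\ep$.
Choose finitely many points $q_a\in Y$ whose directions are $\tau$-dense in $\Sigma_y$, and put
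\[h=\min_a(d_{q_a}-|q_ay|).\]
If $Y$ is a point, put $h=0$.
Near $y$ we have $|h+d_y|\le\tau d_y$.
Lift $h$ to the sequence, using distance functions from sets converging to $\bar B(0,2R)\times\{q_a\}$.
Near $\bar B(0,R+1)\times\{y\}$ the lifts are $1$-Lipschitz and $\lambda_h$-concave, with $\lambda_h$ independent of $r$.

For small $r$, the function $P=g+h$ is $O(1/r)$-concave on $\{r/3<g<3r\}$ and is bounded there by $4\tau r$.
By (S3) with $s=\sqrt\tau\,r$, it is $O(\sqrt\tau)$-Lipschitz on $\{r/2<g<2r\}$.
For $|b|\le1$, the function $P+bg=(1+b)g+h$ is $O(1/r)$-concave.
Hence $P_f+P$ is an $O(\sqrt\tau)$-Lipschitz control for $(f,g)$.

For a unit vector $(a,b)$, the limit of $\langle a,f\rangle+bg$ is $1$-Lipschitz.
It increases by at least $s-O(\tau r)$ under the following move of length $s$.
Translate $v$ by $sa$.
If $b\le0$, move $z$ a distance $|b|s$ toward $y$; if $b>0$, move it a distance $bs$ toward a point $q_{a'}$ realizing the minimum in $h(z)$.
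Now \eqref{eq:up} and \eqref{eq:low} show that $(f,g)$ is an $O(\sqrt\tau)$-chart, which proves (2).

\step{Step 2}
We prove (4).
By (S4), choose near $(0,y)$ a liftable $1$-Lipschitz function $h_0$ that vanishes at $(0,y)$ and such that $\tau h_0$ is $(-\lambda_h-1)$-concave.
Let $r$ be so small that all this holds on the $30r$-ball about $(0,y)$, and let $U$ be the $10r$-ball about a lift of that point.
Put $\beta=\bar\delta/3$ and
\[\hat h=h+\tau h_0+P_f/\beta,\qquad u_j=\beta\hat h+\langle a_j,f\rangle.\]
The $u_j$ are strictly concave, and they form a tight tuple by Lemma \ref{lem:chart}.
Since $\min_j\langle a_j,v\rangle\le-|v|/k$ for $k\ge1$, the limit of $\min u_j$ is negative on the ball except at $(0,y)$.
So $\min u_j$ has a maximum point $\sigma$ that converges to $(0,y)$.

On $U$ we have $|\hat h+g|=O(\tau r)$, so $K_1=U\cap\{f=0,\ \hat h\ge-r\}$ is compact.
By Lemmas \ref{lem:peak} and \ref{lem:tight}(3), $\sigma\in K_1$ and $(f,\hat h)$ is regular on $K_1\setminus\{\sigma\}$.
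Thus $\hat h:K_1\setminus\{\sigma\}\to[-r,\hat h(\sigma))$ is a proper submersion.
By Theorem \ref{thm:si}, $K_1$ is a closed cone over $K_1\cap\{\hat h=-r\}$.

On $U\cap\{r/2<g<2r\}$, the function $\hat h+g=P+\tau h_0+P_f/\beta$ is semiconcave and $O(\sqrt\tau)$-Lipschitz.
It is its own control, so it is $O(\sqrt\tau)$-small.
The functions
\[w^t=r-g+t(\hat h+g)\qquad(0\le t\le1)\]
vanish only in this set, and there $(f,w^t)$ is a $\bar\delta$-chart.
Lemma \ref{lem:iso} identifies $K_1$ with $K_0=\{f=0,\ g\le r\}$, together with their bases.
This proves (4).

\step{Step 3}
Let $S$ be the set of points of $\bar B(x,1)$ with no $\ep$-chart of rank $k+1$.
Along a subsequence it converges to a compact, possibly empty, set $S_\infty$.
By (2), $S_\infty$ misses $\{0<d_y<r_y\}$ for every $y$ as above.
So its projection to $Y$ is discrete, hence finite.
Take the functions $g$ belonging to these finitely many points $y$.
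Choose $r\le\eta$ smaller than all their $r_y$ and than one tenth of their mutual distances.
Then (1)--(4) hold and eventually $r\ge\eta'$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

A \textit{wall} in $X$ is a continuous function $w$ on an open set, together with a compact subset of $w^{-1}(0)$ called its \textit{support}.
The wall \textit{passes through} the points of its support.

\begin{dfn}\label{dfn:dec}
A \textit{partial decomposition} consists of an open set $\Omega\subset X$, a partition of $\Omega$ into finitely many relatively compact \textit{cells}, and finitely many walls, such that:
\begin{enumerate}
\item for each cell $e$, the set $\partial e=\bar e\setminus e$ is compact, and $\bar e$ is a closed cone over $\partial e$ as a marked space;
\item if a cell $e'$ meets $\bar e$, then $e'\subset\bar e$;
\item for each $x\in X$, consider the germ at $x$ of the common zero set of the walls through $x$; each of the sets $\Omega$ and $\bar e$ either contains this germ or is disjoint from it.
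\end{enumerate}
It is \textit{$\delta$-good at $x$} if the walls through $x$ form a $\delta$-chart at $x$ after an invertible linear change.
\end{dfn}

There is no bound on the linear change, so the walls may meet at very small angles.

An \textit{$\ep$-extension near $K$} of a partial decomposition is a partial decomposition obtained by adding cells and walls and enlarging supports.
All additions must lie within distance $1$ of $K$, and the result must be $\ep$-good at every point where the set of walls passing through it has changed.

\begin{prop}\label{prop:step}
Let $K\subset X$ be compact, $0\le k\le n$ and $0<\ep\le\bar\delta$.
There is $\delta\in(0,\ep]$ with the following property.
Suppose a partial decomposition is $\delta$-good at all points of $K$, and there is a $\delta$-chart of rank $k$ at every point of $K\setminus\Omega$.
Then it has an $\ep$-extension near $K$, with open set $\Omega'$, such that there is an $\ep$-chart of rank $k+1$ at every point of $K\setminus\Omega'$.
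\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:step}]
Given $K$ and $\ep$, put $\delta_{n+1}=\ep$ and let $\delta_k$ be given by the proposition for $K$, $k$ and $\delta_{k+1}$.
Charts of rank $0$ exist everywhere, and $\bar\delta$-charts of rank $n+1$ exist nowhere.
Applying the proposition for $k=0,\dots,n$, we see that every partial decomposition that is $\delta_0$-good on $K$ has an $\ep$-extension near $K$ whose cells cover $K$.
Write $\delta_0=\delta(K,\ep)$.

Fix $p\in X$ and let $K_j=\{10j\le d_p\le10j+10\}$.
Put $\ep_j=\bar\delta$ for odd $j$.
For even $j$, let $\ep_j$ be the least of the numbers $\delta(K_{j\pm1},\bar\delta)$.
Start with the empty decomposition and cover $K_0,K_2,K_1,K_4,K_3,\dots$ in this order by $\ep_j$-extensions.
When an even $K_j$ is treated, no wall meets it.
When an odd $K_j$ is treated, only the steps for $K_{j\pm1}$ have affected it, so the decomposition is sufficiently good there.

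We obtain a locally finite partition of $X$ into cells satisfying (1) and (2).
Thus each $\partial e$ is a finite union of cells.
The relation $e'<e$, defined by $e'\subset\partial e$, is a strict partial order.
By induction along it, triangulate $\bar e$ as the cone over the triangulation of $\partial e$.
This identifies $X$ with the complex of chains $e_0<\dots<e_j$.
An extremal subset $E$ meets $\bar e$ either in the empty set or in the cone over $E\cap\partial e$.
By the same induction, $E$ is a subcomplex.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $S$ be the compact set of points of $K\setminus\Omega$ with no $\ep$-chart of rank $k+1$.
We must cover $S$ by cells.
Choose $\nu$ with $\vol B(x,\rho)\ge\nu\rho^n$ for all $x\in K$ and $\rho\le1$.
The constants below are chosen in the order
\[\ell,\ N,\ R,\ \theta\ \text{(depending only on $n$)};\qquad\eta_1,\dots,\eta_N;\qquad\varkappa;\qquad\delta.\]
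None of them depends on the given decomposition, whose walls we call \textit{old}.

\step{Step 1}
We choose a scale.
Each $p\in S$ has a neighborhood that meets only the supports passing through $p$.
We may assume that on this neighborhood those walls are linear functions of a $\delta$-chart, to which they are linearly equivalent, and that it also carries a $\delta$-chart of rank $k$.
Cover $S$ by finitely many such neighborhoods, and multiply the metric and all functions by a sufficiently large constant.
Then about every $x\in S$ both charts are unit $\delta$-charts, and $B(x,1/\delta)$ lies in one of the neighborhoods and within the original distance $1$ of $K$.

Let $\{x_i\}$ be a maximal $1$-separated subset of $S$.
Denote the two charts about $x_i$ by $f_i^{\rm old}$ and $f_i$, with $f_i(x_i)=0$.
Put $\ell=10n$.
By the Bishop--Gromov inequality we can color the $x_i$ with colors $1,\dots,N$, where $N=N(n)$, so that points of the same color are more than $2\ell$ apart.
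Put $R=3\ell N$.

For each $i$ consider the $2k$ \textit{base functions}
\[c_{i,j}^+-(f_i)_j,\qquad c_{i,j}^-+(f_i)_j\qquad(1\le j\le k),\]
with offsets $c_{i,j}^\pm\in[2,3]$.
They are all nonnegative exactly on the preimage of a box $Q_i\subset[-3,3]^k$.

\step{Step 2}
We choose the offsets in general position.
Let $\mathcal V_i$ consist of the old walls whose supports meet $B(x_i,R)$, and the base functions of all $x_l$ with $|x_ix_l|\le R$.
It has $O(1)$ elements.
By Lemma \ref{lem:limit}(2), on $B(x_i,R)$ the maps $f_i^{\rm old}$ and $f_l$ are affine functions of $f_i$ with coisometric linear parts, up to errors that are $\varkappa$-small and bounded by $\varkappa$.
For $l=i$ we take the identity.
Substituting these affine functions assigns to each $w\in\mathcal V_i$ an affine function $\tilde w$ on $\R^k$.
Put
\[w^t=(1-t)w+t\,\tilde w\circ f_i\qquad(0\le t\le1).\]

For $I\subset\mathcal V_i$, choose a coisometry $\pi$ such that $\pi\circ f_i^{\rm old}$ is an invertible linear transform of the old walls in $I$.
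Let $\Phi_I$ consist of $\pi\circ f_i^{\rm old}$ and the base functions in $I$, and define $\tilde\Phi_I$ and $\Phi_I^t$ by the same substitution.
Then $\Phi_I^t$ is an invertible linear transform of $(w^t)_{w\in I}$, and
\begin{equation}\label{eq:err}
\Phi_I^t-\tilde\Phi_I\circ f_i\ \text{ is $O(\varkappa)$-small and bounded by $O(\varkappa)$ on }B(x_i,R).
\end{equation}
Call $I$ \textit{degenerate} if $|\nabla\langle b,\tilde\Phi_I\rangle|<\theta$ for some unit vector $b$.
This does not depend on the offsets.
We claim that for small $\theta=\theta(n)$ the offsets can be chosen so that
\begin{equation}\label{eq:gp}
|\tilde\Phi_I|>\theta\ \text{ on }[-3,3]^k\quad\text{for all $i$ and all degenerate }I\subset\mathcal V_i.
\end{equation}

Choose the offsets independently and uniformly at random.
Let $I$ be degenerate, with $b$ as above and $\theta\le1/2$.
The old part of $\tilde\Phi_I$ has coisometric linear part, and its other components have unit gradients.
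Hence some component of $b$ belonging to a base function is bounded away from zero in terms of $n$.
If \eqref{eq:gp} fails for $I$, then $|\langle b,\tilde\Phi_I(0)\rangle|=O(\theta)$.
Given the other offsets, this confines the offset of that base function to an interval of length $O(\theta)$.
So the event that \eqref{eq:gp} fails for a given $i$ has probability $O(\theta)$.
It is independent of the collection of events with $|x_ix_l|>2R$, and there are only $O(1)$ other events.
The Lov\'asz local lemma \cite{EL} says that finitely many events of probability at most $p$, each independent of all but $d\ge1$ others, can be avoided simultaneously if $4pd\le1$.
This proves the claim.

\step{Step 3}
We construct the tubes.
Put $\eta_0=1$, and let $\eta_c$ be the number $\eta'$ given by Lemma \ref{lem:tube} for $\eta=\eta_{c-1}/100$.
If $x_i$ has color $c$, apply that lemma to $f_i$ with these constants.
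Discard every $g$ for which $\{g<r\}$ misses $S\cap\bar B(x_i,1)$.
Each remaining $g$ defines a \textit{tube} and a closed tube in $B(x_i,R)$:
\[T=\{f_i\in\operatorname{int}Q_i,\ g<r\},\qquad\bar T=\{f_i\in Q_i,\ g\le r\}.\]
The \textit{side} of $T$ is $\bar T\cap\{g=r\}$.
The tubes cover $S$.

By Lemma \ref{lem:tube}(3), the set $\{f_i\in[-4,4]^k,\ g\le r\}$ lies in $B(x_i,\ell)$.
In particular, closed tubes of the same color are disjoint.
Moreover, $f_i$ is a proper submersion from $\{f_i\in(-4,4)^k,\ g\le r\}$ to $(-4,4)^k$, with $\{g=r\}$ as an additional mark.
Theorem \ref{thm:si} and Lemma \ref{lem:tube}(4) give a homeomorphism
\begin{equation}\label{eq:prod}
\bar T\cong Q_i\times\bar C(L)
\end{equation}
whose first component is $f_i$ and which takes the side to $Q_i\times L$.

We claim that a closed tube $\bar T'$ misses the side of every tube $T$ of smaller color.
Let $T'$ be defined by $f_l,g',r'$, so that $r'\le r/100$.
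Suppose $z\in\bar T'$ lies on the side of $T$, and pick $y\in S\cap\bar B(x_l,1)$ with $g'(y)<r'$.
Since $f_l$ is $\varkappa$-close to an isometric image of $f_i$, Lemma \ref{lem:tube}(3) gives
\[|g(y)-r|\le d^\perp_{f_i}(y,z)+r/10\le3r'+O(\sqrt\varkappa)+r/10<r/2,\]
provided $\sqrt\varkappa\ll\eta_N$.
By Lemma \ref{lem:tube}(2) there is then an $\ep$-chart of rank $k+1$ at $y$, contradicting $y\in S$.

\step{Step 4}
We add the tubes one at a time, in increasing order of color, and first describe the walls.
Let $T$ be the next tube, belonging to $x_i$.
Let $\mathcal W(T)$ consist of the base functions of $x_i$ and all walls whose current supports meet $\bar T$.
Add $\bar T\cap w^{-1}(0)$ to the support of each $w\in\mathcal W(T)$; a base function becomes a wall when it is first used.
Also introduce the wall $r-g$, supported on the side of $T$.

By Step 3, $\mathcal W(T)$ contains no side wall of an earlier tube of this construction.
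A support spreads by at most $2\ell$ during each color.
By induction on the color and the choice of $R$, we have $\mathcal W(T)\subset\mathcal V_i$.
In particular, all these functions are defined near $\bar T$.

Let $z\in\bar T$ and $t\in[0,1]$, and let $I$ be the set of $w\in\mathcal W(T)$ with $w^t(z)=0$.
By \eqref{eq:err} we have $|\tilde\Phi_I(f_i(z))|=O(\varkappa)<\theta$, so $I$ is nondegenerate by \eqref{eq:gp}.
Hence there is an invertible linear map $M$ with $\|M\|\le1/\theta$ such that $M\tilde\Phi_I$ has coisometric linear part.
By \eqref{eq:err} again, $M\Phi_I^t$ is a $(\delta+O(\varkappa/\theta))$-chart at $z$.
If $g(z)=r$, then $(M\Phi_I^t,r-g)$ is an $(\ep/2+O(\varkappa/\theta))$-chart at $z$.
For small $\varkappa$ and $\delta$, both are $\ep$-charts.

Taking $t=0$, we see that after $T$ is added the walls are $\ep$-good at all points of $\bar T$.
Nothing changes outside $\bar T$.

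\step{Step 5}
It remains to describe the cells.
Divide $T$ into \textit{classes} according to the signs $+,0,-$ of the functions in $\mathcal W(T)$.
The base functions of $x_i$ do not depend on $t$.
So, by Step 4 and Lemma \ref{lem:chart}, we may apply Lemma \ref{lem:iso} to $K_t=\bar T$ and the functions $w^t$ and $r-g$.
At $t=1$ all the $w^t$ are affine functions of $f_i$.
Together with \eqref{eq:prod}, this shows that for every nonempty class $e$ there is a convex polytope $\Pi$ with
\begin{equation}\label{eq:cell}
(\bar e,e)\cong(\Pi\times\bar C(L),\ \operatorname{relint}\Pi\times C(L))
\end{equation}
as marked spaces.
It also shows that $\bar e$ is the subset of $\bar T$ defined by the corresponding weak sign conditions.
In particular, $e$ is connected and satisfies Definition \ref{dfn:dec}(1), and the closure of a class meets $T$ in a union of classes.

Let $\Omega$ now denote the open set just before $T$ is added.
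A wall through a point of a class $e$ belongs to $\mathcal W(T)$, and so vanishes on all of $e$.
By Definition \ref{dfn:dec}(3), the indicator functions of $\Omega$ and of each earlier closed cell are locally constant on $e$, hence constant.
We take as new cells the nonempty classes disjoint from $\Omega$.
Together with the earlier cells they partition $\Omega\cup T$.

The closure of a new cell misses the open set $\Omega$, so it meets no earlier cell.
With the two preceding paragraphs, this proves Definition \ref{dfn:dec}(2).
The sets $T$ and $\bar e$ are defined by sign conditions on $\mathcal W(T)\cup\{r-g\}$, and each of these walls passes through all its zeros in $\bar T$.
This gives Definition \ref{dfn:dec}(3) for the new sets.
For the earlier sets it persists, because the common zero sets can only shrink.

When all tubes have been added, we have an $\ep$-extension near $K$ that covers $S$.
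\end{proof}

\section{Proofs of Theorems \ref{thm:link} and \ref{thm:iter}}\label{sec:link}

Both theorems follow from a description of the fibers of regular maps.

\begin{thm}\label{thm:fiber}
Let $E$ be a primitive extremal subset, and let $m$ be the largest rank of a regular map at a point of $\mathring E$.
There is a compact open subset $L_E$ of a fiber of a regular map of rank $m+1$, possibly empty and disjoint from $E$, with the following property.
If $f$ is regular of rank $k$ at $x\in\mathring E$, then the germ at $x$ of the fiber of $f$ is homeomorphic, as a pointed marked space, to the germ at $(0,o)$ of $\R^{m-k}\times C(L_E)$.
\end{thm}

\begin{proof}
Take a regular map $f_0$ of rank $m$ at some $x_0\in\mathring E$.
It is not extendable, and Theorem \ref{thm:cn} gives a neighborhood $D\times C(L_E)$ of $x_0$.
By maximality of $m$, the set $E$ meets this neighborhood exactly in the ridge.

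For a regular map $f$ of rank $k$, let $Z(f)$ be the set of points of $\mathring E$ in its domain at which the conclusion fails.
By Theorem \ref{thm:cn}, $Z(f)$ is closed in that part of $\mathring E$.
Suppose some $Z(f)$ is nonempty, and let $k\le m$ be the largest rank for which this happens.

\step{Step 1}
A regular map $f$ of rank $k$ is not extendable at any point of $Z(f)$.
This is clear if $k=m$.
If $k<m$ and $f$ is extendable, then its fiber is locally the product of $\R$ with a fiber of rank $k+1$, for which the conclusion holds.
By the second part of Theorem \ref{thm:cn}, $Z(f)$ therefore coincides with the ridge near each of its points.
So it is locally the image of a continuous section of $f$.

The definition of $Z(f)$ involves only the marked topology of the fibers.
It thus makes sense in limits of rescalings of $X$ at points tending to a point of $\mathring E$, with $\mathring E$ replaced by the limit of $E$.
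Theorem \ref{thm:cn} for families gives the following principle.
If a regular map of rank $k$ is defined on such a convergent family, then the set $Z$ of the limit map is the limit of the sets $Z$ of the approximating maps, and it is again locally a section.

\step{Step 2}
We show that if $x\in Z(f)$ and $f'$ is another regular map of rank $k$ at $x$, then $x\in Z(f')$.
Write $f=\bar u$ and $f'=\bar u'$.

Pass to $T_x$ and to the differentials of both tuples, which is allowed by Lemma \ref{lem:tight}(4).
Suppose we have reached a cone $\R^l\times C$ with $l<k$.
The set $Z(f)$ is a $k$-manifold through its vertex, so it contains a point outside $\R^l\times\{o\}$.
Blowing up at this point splits off one more line, along which the differentials are affine.
We end with a cone $\R^k\times C$, where $C$ is the Euclidean cone over a space $\Sigma$.
By a diagonal argument, it is a limit of rescalings of $X$ at points tending to $x$.
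Its marks are invariant under $\R^k$, its vertex lies in $Z(f)$, and the tuples have the form
\[u_j(v,z)=\langle b_j,v\rangle+\phi_j(z),\qquad u_j'(v,z)=\langle b'_j,v\rangle+\phi'_j(z).\]

The linear map $f(\cdot,o)$ is invertible, since otherwise a line in one fiber would lie in $Z(f)$.
So the fiber of $f$ through the vertex is a graph over $C$.
Thus the germ of $C$ at $o$ is not that of $\R^{m-k}\times C(L_E)$.

We claim that $\diam\Sigma\le\pi/2$.
Otherwise there is $q\in C$ such that $d_q$ increases in some direction at $o$.
Let $a_0,\dots,a_k$ be the vertices of a regular simplex centered at $0\in\R^k$, and consider
\begin{equation}\label{eq:std}
u_j^0=d_{(a_j,o)}\quad(0\le j\le k),\qquad\text{or $u_0^0=0$ if }k=0.
\end{equation}
The comparison angles between the points $(a_j,o)$ at the vertex are obtuse.
So this tuple and its lifts are tight near the vertex, by (S1).
The fiber of its difference map through the vertex is $\{0\}\times C$.
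For small $\beta>0$, the tuple $u_j^0+\beta d_{(0,q)}$ has the same difference map and is tight and ascending.
Its lifts therefore have extendable difference maps.
By Step 1 the germ of $C$ at $o$ is that of $\R^{m-k}\times C(L_E)$, a contradiction.

A vector supporting $u_j'$ at the vertex has the form $(-b_j',z_j)$.
These vectors can be chosen pairwise obtuse, and $\langle z_i,z_j\rangle\ge0$ by the claim.
Hence the $b_j'$ are pairwise obtuse, and so affinely independent.
Therefore $f'(\cdot,o)$ is invertible, the fiber of $f'$ is also a graph over $C$, and the vertex lies in $Z(f')$.
By Step 1, $x$ is a limit of points of the original set $Z(f')$, so it belongs to that set.

\step{Step 3}
Let $Z$ be the closure in $\mathring E$ of the union of all $Z(f)$ with $f$ of rank $k$.
By Step 2, $Z$ coincides with $Z(f)$ in the domain of each such $f$.
There is no regular map of rank greater than $k$ at a point of $Z$: a subtuple would give an extendable map of rank $k$, contrary to Step 1.

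We show by reverse induction on $j$ that every regular map $f$ of rank $j$ restricts to an open map on $Z$.
For $j\ge k$ this follows from what was just said.
Let $j<k$ and $p\in Z$.
If $f$ is extendable at $p$, use the induction hypothesis.
If not, take a small neighborhood $V\cong D\times C(L)$ as in Theorem \ref{thm:cn}.
The set $Z\cap V$ contains a $k$-ball, so it does not lie in the $j$-dimensional ridge.
On its part outside the ridge, the map $(f,g)$ to $D\times(0,1)$ is proper, and it is open by induction.
Hence it is onto, and $f(Z\cap V)=D$.
As $V$ is arbitrarily small, $f|_Z$ is open at $p$.

\step{Step 4}
The closed set $E'=Z\cup(E\setminus\mathring E)$ is extremal.
Indeed, let $q\notin E'$ and let $p$ be a local minimum point of $d_q|_{E'}$.
If $p\in E\setminus\mathring E$, then $p$ is critical because that set is extremal.
If $p\in Z$ were not critical, then $d_q$ would be regular of rank $1$ at $p$ by Lemma \ref{lem:tight}(3).
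It would then be open on $Z$, which is impossible at a local minimum.

Since $E'$ meets $\mathring E$, we get $E'=E$, and so $x_0\in Z$.
If $k<m$, this contradicts Step 3.
If $k=m$, it says that $x_0\in Z(f_0)$, contrary to the definition of $L_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
The case $k=0$ of Theorem \ref{thm:fiber} shows that $\mathring E$ is an $m$-manifold with link $L_E$.
Every extremal subset meeting $L_E$ contains $x_0$, and hence contains $E$.
Since $L_E$ is open in a fiber of rank $m+1$, the theorem applied to $F\supsetneq E$ shows that, near a point of $L_E\cap\mathring F$, it is homeomorphic to $\R^{\dim F-m-1}\times C(L_F)$.
These homeomorphisms preserve marks, and hence strata.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iter}]
For $E=X$ the link $L_E$ is empty.
So the fibers of regular maps are manifolds in the open set $\mathring X$.
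Let $\Sigma$ be a $(k+1)$-th iterated space of directions at $p\in\mathring X$, and let $C$ be its Euclidean cone.
Then $\R^k\times C$ is an iterated tangent cone, so it is a limit of rescalings of $X$ at points tending to $p$.
Applying Theorem \ref{thm:cn} to the tuple \eqref{eq:std} and its lifts, we find that $C$ is a manifold.

The same holds for the tangent cones of $\Sigma$.
By Perelman's conical neighborhood theorem \cite{Per:alex}, \cite{K:stab}, $\Sigma$ is locally homeomorphic to these cones, so it is a closed manifold.
Since $C$ is a manifold at its vertex, $\Sigma$ is homotopy equivalent to a sphere of the same dimension.
The topological Poincar\'e conjecture, known in all dimensions, completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:pl}}\label{sec:pl}

\begin{proof}[Proof of Theorem \ref{thm:pl}]
By Theorem \ref{thm:fiber}, $X$ and all fibers of regular maps are manifolds.
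We show that, in the triangulation of Section \ref{sec:main}, the link of every simplex has the homotopy type of a sphere; the empty set counts as a sphere.
The link of a chain is a join of complexes of chains in sets of the form
\[\{c:c<e\},\qquad\{c:e<c<e'\},\qquad\{c:e<c\}.\]
So it suffices to treat these three complexes.

The first is $\partial e$, which by \eqref{eq:cell} is the join of $\partial\Pi$ and $L$.
The cone $C(L)$ is open in a fiber of a regular map, so it is a manifold and $L$ has the homotopy type of a sphere.

For the other two, let $x\in e$ be an interior point of a maximal simplex of $\bar e$.
Computed in the triangulation, the local homotopy types at $x$ of $\partial e'\setminus e$ and $X\setminus e$ are those of the second and third complexes.
Now consider the walls through $x$ just after $e$ was created.
They form a regular map, say to $\R^j$, and near $x$ the cell $e$ is its zero set.
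Theorem \ref{thm:cn} identifies $(X,e)$ near $x$ with $(\R^j\times C(L'),\{0\}\times C(L'))$.
The cell $e'$ was created no later than $e$, because $\bar e'$ meets $e$.
So near $x$ it is given by sign conditions on these walls.
Thus $\partial e'$ corresponds to $\partial\Gamma\times C(L')$, where $\Gamma$ is an intersection of coordinate hyperplanes and half-spaces and $\partial\Gamma$ is its relative boundary.
Both $\partial\Gamma\setminus\{0\}$ and $\R^j\setminus\{0\}$ have the homotopy types of spheres, as required.

Since $X$ is a manifold, these spheres have the same dimensions as the links.
By induction and the three-dimensional Poincar\'e conjecture, all links of dimension at most $3$ are PL spheres.
Hence $X\setminus A$ is a PL manifold, where $A$ is the $(n-5)$-skeleton.
This finishes the proof if $n\le4$.

If $n\ge5$, then $X$ admits a PL structure if and only if its Kirby--Siebenmann class in $H^4(X;\mathbb Z/2)$ vanishes \cite{KS}.
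This class restricts to zero on $X\setminus A$.
The restriction is injective, because by duality $H^4(X,X\setminus A;\mathbb Z/2)$ is the $(n-4)$-th locally finite homology group of $A$, which is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
In a triangulated topological $4$-manifold, the vertex links are simply connected closed $3$-manifolds, hence spheres.
So the manifold is PL, and PL $4$-manifolds are smoothable.
Conversely, a Riemannian metric on a closed smooth manifold is an Alexandrov metric.
\end{proof}

\begin{rem}
For $n\ge5$ we do not claim that the triangulation of Section \ref{sec:main} is itself the PL structure of Theorem \ref{thm:pl}.
Nor does the construction give Lipschitz bounds for the triangulating homeomorphism.
\end{rem}

Our triangulation depends on choices, and the following remains open.

\begin{ques}
Is its PL type independent of these choices?
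If so, is it eventually constant along noncollapsing convergent sequences of compact Alexandrov spaces?
\end{ques}

\end{document}
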